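\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\calg}{\mathcal G}
\newcommand{\calb}{\mathcal B}
\newcommand{\calh}{\mathcal H}
\newcommand{\calm}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{A sharp bound on the dimension of the Rauzy gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For $d\geq3$, let $\De=\{x\in\RR^d: x_j\geq0,\ x_1+\dots+x_d=1\}$. Let $A_i$ be the matrix which replaces the $i$th coordinate of a vector by the sum of all its coordinates, and define $T_1,\dots,T_d:\De\to\De$ by
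$$
T_i(x)=\frac{A_ix}{2-x_i}.
$$
Given a word $w=i_1\cdots i_n$, write $A_w=A_{i_1}\cdots A_{i_n}$, $T_w=T_{i_1}\circ\dots\circ T_{i_n}$ and $\De_w=T_w(\De)$. The Rauzy gasket on $d$ letters \cite{as} is the compact set
$$
\calg_d=\bigcap_{n\geq1}\ \bigcup_{|w|=n}\De_w .
$$
The classical gasket is $\calg_3$.

This set arose independently in work on percolation, interval exchanges, pseudogroups of rotations and Novikov's problem; see \cite{deleo} for the history. Avila, Hubert and Skripchenko \cite{ahs} proved that $\dim_H(\calg_3)<2$. Fougeron \cite{fou} lowered the bound to $1.825$, and Pollicott and Sewell \cite{ps} to $1.7415$. Jiao, Li, Pan and Xu \cite{jlpx,lpx} and Jurga \cite{jurga} then identified $\dim_H(\calg_3)$ with the affinity exponent $s_3$, whose definition is recalled in section 2. Recently De Leo \cite{deleo} showed by a large computation that $1.6853<s_3<1.6854$. Less is known for $d\geq4$: Fougeron proved $\dim_H(\calg_d)<d-1$, and De Leo proved $\dim_H(\calg_4)\leq2.3885$. We determine, for every $d$, exactly which Hausdorff measures vanish on the gasket.

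\begin{thm}\label{short}
For every $d\geq3$,
$$
\calh^s(\calg_d)=\infty\quad\hbox{if }s<s_d,
\qquad\qquad
\calh^s(\calg_d)=0\quad\hbox{if }s\geq s_d .
$$
In particular $\dim_H(\calg_d)=s_d$. Moreover, $s_d=\log_2d+O(d^{-0.58})$.
\end{thm}

At the critical exponent there is room for a power of a logarithm. For the classical gasket this reads as follows.

\begin{thm}\label{classical}
If $\psi(r)=r^{\dim_H(\calg_3)}(\log 1/r)^{0.84}$, then $\calh^\psi(\calg_3)=0$.
\end{thm}

To our knowledge, the dimension formula is new for all $d\geq4$, and the vanishing of the critical measure is new for all $d\geq3$. We do not narrow De Leo's numerical interval for $s_3$. It is used in Theorem \ref{classical} only to evaluate the power of the logarithm.

The gaskets are linked to the Markoff--Hurwitz equation in $d+1$ variables, whose integer solutions are counted by an exponent $\beta_d$ \cite{baragar,gmr}. We obtain $\dim_H(\calg_d)\geq(1-1/d)\beta_d$. This is an instance of a conjecture of De Leo, proved for $d=3$ in \cite{deleo}. It gives, for example, $\dim_H(\calg_4)\geq2.055$.

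Section 2 states the two technical results behind these theorems. Section 3 contains estimates for the matrices $A_w$ and the simplices $\De_w$. In section 4 we construct covers which prove the upper bound. In section 5 we find the dimension of stationary measures on projective spaces of any dimension, and in section 6 we deduce the lower bound. Section 7 gives explicit bounds on $s_d$ and completes the proofs.

\section{A formal statement}

Let $\sigma_1(g)\geq\dots\geq\sigma_d(g)$ be the singular values of $g\in\SL_d(\RR)$, so that $\|\wedge^jg\|=\sigma_1\cdots\sigma_j$. We abbreviate $\sigma_j(A_w)$ to $\sigma_j(w)$.

\begin{definition}[The affinity exponent]
For $s=k+\theta$, with $k\in\{0,\dots,d-2\}$ and $\theta\in[0,1]$, let
\begin{equation}\label{phi}
\phi^s(w)=\frac{\sigma_2(w)}{\sigma_1(w)}\cdots\frac{\sigma_{k+1}(w)}{\sigma_1(w)}\left(\frac{\sigma_{k+2}(w)}{\sigma_1(w)}\right)^{\theta}
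=\frac{\|\wedge^{k+1}A_w\|^{1-\theta}\,\|\wedge^{k+2}A_w\|^{\theta}}{\|A_w\|^{1+s}} .
\end{equation}
Then $s_d$ is the infimum of those $s$ for which $Z(s):=\sum_w\phi^s(w)$ is finite, the sum being over all finite words.
\end{definition}

Proposition \ref{bounds} below, which does not depend on sections 4--6, shows that
\begin{equation}\label{range}
1<s_d<d-1 .
\end{equation}
Our upper bound takes the following form. By \eqref{range}, it always applies with $\alpha=0$.

\begin{thm}\label{upper}
Let $\theta_d=\max\{0,s_d-d+2\}$. Suppose that $0\leq\alpha\leq1$ and $\alpha(s_d+\theta_d-2)<1-\theta_d$. Then $\calh^\psi(\calg_d)=0$ for $\psi(r)=r^{s_d}(\log1/r)^\alpha$.
\end{thm}

The lower bound comes from a general result. Let $\nu$ be a finitely supported probability measure on $\SL_d(\RR)$ whose support generates a Zariski dense semigroup. We use the following standard facts \cite{gm,bq}.
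\begin{itemize}
\item The Lyapunov exponents $\la_0>\la_1>\dots>\la_{d-1}$ of $\nu$ are distinct.
\item There is a unique $\nu$-stationary probability measure $\mu$ on $\mathrm P(\RR^d)$.
\item For $1\leq j<d$, a stationary probability measure on $\mathrm P(\wedge^j\RR^d)$ gives zero mass to every hyperplane. The same is true for the transposed walk.
\end{itemize}

\begin{definition}[Entropy and exponents]
Let $g$ and $x$ be independent, with laws $\nu$ and $\mu$. The Furstenberg entropy is the mutual information $h=H(g)-H(g\mid gx)$. Put $\chi_j=\la_0-\la_j$ and, for $s=k+\theta$ as above,
$$
\chi(s)=\chi_1+\dots+\chi_k+\theta\chi_{k+1}.
$$
\end{definition}

\begin{thm}\label{measures}
For every such $\nu$, the dimension of $\mu$ is the unique $s\in[0,d-1]$ with $\chi(s)=h$.
\end{thm}

\begin{rem}
For $d=3$, under separation hypotheses, Theorem \ref{measures} is due to Li, Pan and Xu \cite{lpx} and to Jurga \cite{jurga}. Its analogue for affine systems on $\RR^d$ was recently proved by Li, Pan and Zhang \cite{lpz}. From them we take the idea that positive dimension in the fibres of a projection forces the projection to be large. They exploit this through an entropy increase theorem of Wu. We use Lusin's theorem and a coupling instead, in the spirit of the drift argument of Benoist and Quint \cite{bq11}.
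\end{rem}

\section{Simplex estimates}

Unless indicated otherwise, the constants in $\ll$, $\asymp$ and $O(\cdot)$ depend only on $d$. We deal with the neutral fixed points by the usual inducing \cite{mu}.

\begin{definition}[Blocks]
A block is a word $i^nj$ with $n\geq1$ and $i\neq j$. Let $\calb^n$ be the set of concatenations of $n$ blocks, and let $\calb^*=\bigcup_{n\geq0}\calb^n$.
\end{definition}

A sequence of letters which is not eventually constant splits uniquely into blocks. Every finite word lies in $\calb^*$ or does so after one letter is appended. Appending a letter changes singular values by bounded factors, so
\begin{equation}\label{blocksum}
Z(s)\asymp\sum_{v\in\calb^*}\phi^s(v).
\end{equation}

Let $\one=(1,\dots,1)^T$, let $\ell(w)=\one^TA_w$ be the row of column sums of $A_w$, and put $N(w)=\ell(w)\one/(d-1)\asymp\sigma_1(w)$. Appending the letter $i$ adds $\ell_i(w)$ to every entry of $\ell(w)$ except the $i$th. Hence $N(wi)=N(w)+\ell_i(w)$, and in particular $N(w)>|w|$.

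\begin{lemma}[Norm estimate]\label{norm}
If $v\in\calb^*$, then $N(v)/4\leq\ell_j(v)\leq N(v)$ for all $j$. Consequently, for every letter $i$ and word $w$,
$$
N(vi)\geq\tfrac54N(v),\qquad \tfrac14N(v)N(w)\leq N(vw)\leq N(v)N(w),\qquad \phi^s(vw)\ll\phi^s(v)\phi^s(w).
$$
\end{lemma}

\begin{proof}
Define $c(w)$ by $c_j(w)=N(w)-\ell_j(w)$. The entries of $c(w)$ sum to $N(w)$, and the rule above gives $c(wi)=A_ic(w)$. By induction $c(w)$ is a positive vector, so $\ell_j(w)\leq N(w)$ and $N(wi)\leq2N(w)$.

The claim is clear for the empty word. Otherwise $v=wij$ with $i\neq j$, and both $c_i(v)=N(w)$ and $c_j(v)=N(wi)$ are at least $N(v)/4$. Each $\ell_k(v)=\sum_{l\neq k}c_l(v)$ contains one of these two terms. The consequences follow from $\ell(vw)=\ell(v)A_w$ and \eqref{phi}.
\end{proof}

Versions of the next estimate appear in \cite{ad,deleo}.

\begin{lemma}[Singular value estimate]\label{second}
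For every word $w$ we have $\sigma_2(w)\ll1$. Hence $\sigma_d(w)\gg N(w)^{-1}$ and $\phi^s(w)\ll N(w)^{-s}$.
\end{lemma}

\begin{proof}
For a row vector $z$, put $\operatorname{osc}(z)=\max_jz_j-\min_jz_j$. The vector $zA_i-z_i\one^T$ is $z$ with its $i$th entry replaced by $0$. So $\operatorname{osc}(zA_i)\leq\operatorname{osc}(z)$ whenever $\min_j z_j\leq0\leq\max_j z_j$.

Suppose that $zA_w\one=0$. For each prefix $w'$ of $w$, the vector $zA_{w'}$ annihilates a positive vector, so it satisfies this condition. Thus
$$
\|zA_w\|_\infty\leq\operatorname{osc}(zA_w)\leq\operatorname{osc}(z)\leq2\|z\|_\infty
$$
on a hyperplane, which bounds $\sigma_2(w)$. The rest follows from $\det A_w=1$ and \eqref{phi}.
\end{proof}

\begin{lemma}[Tube estimate]\label{tube}
Let $1\leq s<d-1$, $v\in\calb^*$ and $Q\geq1$. Suppose that $E\subset\De$ lies within distance $O(1/Q)$ of a segment in $\De$. Then $T_v(E)$ is covered by $O(\phi^s(v)Q^{1-s}r^{-s})$ balls of radius $r$, for some $r$ with
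$$
Q^{-1}N(v)^{-2}\ll r\ll Q^{-1}N(v)^{-1}.
$$
\end{lemma}

\begin{proof}
Write $N=N(v)$, $\ell=\ell(v)$ and $s=k+\theta$ with $k=\lfloor s\rfloor$. We have $T_v=N^{-1}A_v\circ R$, where $R(x)=Nx/\ell x$. The map $R$ sends segments to segments, and by Lemma \ref{norm} it is $O(1)$-Lipschitz on $\De$. So $R(E)$ lies in an ellipsoid in the hyperplane $\{\ell x=N\}$, with one semi-axis $\asymp1$ and the others $\asymp1/Q$.

Let $\rho_1\geq\dots\geq\rho_{d-1}$ be the singular values of $N^{-1}A_v$ on $\ker\ell$. The matrix $A_v$ maps $\ker\ell$ to $\one^\perp$. It maps the unit normal of $\ker\ell$ to a vector at distance $|\ell|/\sqrt d\geq N/4$ from $\one^\perp$. Therefore
$$
\rho_1\cdots\rho_j\leq4N^{-j-1}\|\wedge^{j+1}A_v\|\qquad(1\leq j<d).
$$
It follows that $\rho_1\cdots\rho_k\rho_{k+1}^\theta\ll\phi^s(v)$. Lemma \ref{second} gives $\rho_1\ll N^{-1}$ and $\rho_{d-1}\geq\sigma_d(v)/N\gg N^{-2}$.

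Thus $T_v(E)$ lies in an ellipsoid whose semi-axes $r_1\geq\dots\geq r_{d-1}$ satisfy $r_1\cdots r_kr_{k+1}^\theta\ll\phi^s(v)Q^{1-s}$, by submultiplicativity of the norms of exterior powers. This ellipsoid is covered by $O(r_1\cdots r_k/r^k)$ balls of radius $r=r_{k+1}$. Since $k\geq1$, we have $\rho_{d-1}/Q\ll r\leq r_2\ll\rho_1/Q$.
\end{proof}

The matrices $A_i$ generate a Zariski dense semigroup in $\SL_d(\RR)$ (see the appendix). This has the following familiar consequence; compare \cite{feng}.

\begin{lemma}[Connecting words]\label{connect}
\leavevmode
\begin{enumerate}
\item[a)] For each $\eps>0$ there are $c>0$ and a finitely supported probability measure $q$ on words, charging the empty word and every letter, such that
$$
q\{u:|\wedge^j(gA_u)z|<c\|\wedge^jg\|\}<\eps
$$
for all $g\in\SL_d(\RR)$, all $1\leq j<d$ and all unit vectors $z\in\wedge^j\RR^d$.
\item[b)] There is a finite set $F$ of words such that, for any words $w,w'$, some $u\in F$ satisfies $\phi^s(wuw')\gg\phi^s(w)\phi^s(w')$ for all $s$.
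\end{enumerate}
\end{lemma}

\begin{proof}
a) There is a unit vector $z'$ with $|\wedge^jg\,y|\geq\|\wedge^jg\|\,|\langle y,z'\rangle|$ for all $y$. So it suffices to bound $\langle\wedge^jA_uz,z'\rangle$ from below.

Let $q_L$ be the law of a uniformly random word whose length is uniform in $\{0,\dots,L-1\}$. For large $L$ we have $q_L\{u:\langle\wedge^jA_uz,z'\rangle=0\}<\eps$ for all $j$ and all unit $z,z'$. Otherwise, along a subsequence, the laws of the lines through $\wedge^jA_uz_L$ would converge to a stationary measure giving mass at least $\eps$ to a hyperplane. Take $q=q_L$ for one such $L\geq2$. The constant $c$ exists by compactness of the set of pairs $(z,z')$.

b) Take $\eps=1/d$ and let $F$ be the support of $q$. For each $j$, apply a) with $g=A_w$ and with $z$ along a longest axis of the image of the unit ball under $\wedge^jA_{w'}$. Then one word $u\in F$ satisfies $\|\wedge^jA_{wuw'}\|\gg\|\wedge^jA_w\|\,\|\wedge^jA_{w'}\|$ for all $j$. Since $\|A_{wuw'}\|\ll\|A_w\|\,\|A_{w'}\|$, the claim follows from \eqref{phi}.
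\end{proof}

\section{Cover estimates}

In this section $s=s_d$. We show that many simplices crowd along an edge of $\De$, so that it is cheaper to cover them together than separately. We then make this saving along almost every sequence. For planar self-affine sets, the relation between such concentration and Hausdorff measure is studied in \cite{barany}.

Write $[w]$ for the set of infinite sequences beginning with $w$. The first lemma is a version of Patterson's construction.

\begin{lemma}[Mass estimate]\label{mass}
There is a probability measure $\PP$ on infinite sequences such that, for every word $w$, every $v\in\calb^*$, every letter $i$ and every $n\geq1$,
$$
\PP[w]\gg\phi^s(w),\qquad \PP[v]\ll\phi^s(v),\qquad \PP[vi^n]\ll\phi^s(v)n^{1-s}.
$$
\end{lemma}

\begin{proof}
We first show that $Z(s)=\infty$. Put $Z_n(t)=\sum_{v\in\calb^n}\phi^t(v)$. Lemma \ref{norm} gives $Z_{n+n'}(t)\leq CZ_n(t)Z_{n'}(t)$, and Lemma \ref{second} gives $Z_1(t)\ll\sum_mm^{-t}$. So each $Z_n$ is finite and continuous on $(1,d-1]$. If $Z(s)$ were finite, then $CZ_n(s)<1$ for some $n$. The same would hold at some $t\in(1,s)$, and \eqref{blocksum} would give $Z(t)<\infty$, a contradiction.

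For $t>s$, give each finite word $w$ the mass $\phi^t(w)/Z(t)$. Let $\PP$ be a weak limit of these measures as $t\downarrow s$, in the compact space of finite and infinite words. Since $Z(t)\to\infty$, it is carried by the infinite words. By Lemmas \ref{connect} and \ref{norm},
$$
\sum_{w'}\phi^t(ww')\gg\phi^t(w)Z(t)\qquad\hbox{and}\qquad\sum_{w'}\phi^t(vw')\ll\phi^t(v)Z(t),
$$
which gives the first two estimates. A word beginning with $i^n$ either equals $i^m$ or begins with a block $i^mj$, for some $m\geq n$. Hence
$$
\sum_{w'}\phi^t(vi^nw')\ll\phi^t(v)Z(t)\sum_{m\geq n}m^{-t},
$$
which gives the third.
\end{proof}

The next lemma uses the words in two letters, which also underlie the bound $s_3\geq3/2$ of \cite{jlpx}.

\begin{lemma}[Edge Lemma]\label{edge}
For each large $Q$ there is an integer $L\asymp\log Q$ with the following property. For every $v\in\calb^*$ there is a union of cylinders $S(v)\subset[v]$ such that:
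\begin{enumerate}
\item[a)] $\PP(S(v))\gg\phi^s(v)Q^{2-s-\theta_d}$;
\item[b)] the simplices $\De_w$ corresponding to these cylinders lie in $T_v(E)$, for a set $E\subset\De$ within distance $O(1/Q)$ of a segment in $\De$;
\item[c)] membership of $S(v)$ is determined by the $L$ blocks which follow $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $w$ runs over the words in the letters $1$ and $2$, the pair $(\ell_1(w),\ell_2(w))$ runs exactly once over the coprime pairs of positive integers, by Euclid's algorithm. Also $\ell_j(w)=\ell_1(w)+\ell_2(w)-1$ for $j\geq3$. Let $W$ consist of those $w$ with $Q\leq\ell_1(w),\ell_2(w)<2Q$. Then $\#W\asymp Q^2$, each $w\in W$ has $N(w)\asymp Q$, and no word of $W$ is a prefix of another.

Let $w\in W$. The matrix $A_w$ does not change the coordinates $x_3,\dots,x_d$, and $\ell(w)x\geq Q$ on $\De$. Hence $\De_w$ lies in
$$
E_0=\{x\in\De:x_3,\dots,x_d\leq1/Q\}.
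$$
Acting on rows, $A_w$ fixes $e_3^T,\dots,e_d^T$ and sends $\one^T$ to $\ell(w)$. Testing on $\one^T\wedge e_3^T\wedge\dots\wedge e_{j+1}^T$ shows that $\|\wedge^jA_w\|\gg Q$ for $1\leq j<d$. By \eqref{phi},
$$
\phi^s(w)\gg Q^{-s-\theta_d}.
$$

By Lemma \ref{connect} and the pigeonhole principle, there is $u\in F$ such that $\phi^s(vuw)\gg\phi^s(v)\phi^s(w)$ for $\gg Q^2$ words $w\in W$. Let $S(v)$ be the union of the corresponding disjoint cylinders $[vuw]$. Then a) follows from Lemma \ref{mass}. Part b) holds with $E=T_u(E_0)$, because $F$ is finite and $T_u$ is Lipschitz and preserves segments.

Finally, $N(uw)\ll Q$, whereas a word in $\calb^L$ has $N\geq(5/4)^L$. For a suitable $L\asymp\log Q$, no word in $\calb^L$ can therefore be a prefix of $uw$. This gives c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Every point of $\calg_d$ lies in $\bigcap_n\De_{i_1\cdots i_n}$ for some sequence. Since $T_i^n(\De)$ shrinks to a vertex, the eventually constant sequences account for only countably many points. They also form a $\PP$-null set, by Lemma \ref{mass}. We discard them.

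Fix a large $Q$ and put $a=s+\theta_d-2$. Given a sequence, let $v_n$ be its first $nL$ blocks, and let $X_n=\log N(v_n)$. Let $\tau$ be the least $n\geq0$ for which the sequence lies in $S(v_n)$. The event $\{\tau\geq n\}$ is determined by $v_n$. On this event, the conditional probability given $v_n$ that $\tau=n$ is $\gg Q^{-a}$, by Lemmas \ref{mass} and \ref{edge}. Hence $\EE(\tau+1)\ll Q^a$.

Given any number of initial blocks, the next block $b$ has length greater than $m$ with probability $O(m^{1-s})$. Also $N(b)\ll|b|$. So Lemma \ref{norm} gives $\EE(X_{n+1}-X_n\mid v_n)\ll L$, and therefore
$$
\EE X_\tau\leq X_0+\sum_{n\geq0}\EE\big(1_{\{\tau\geq n\}}(X_{n+1}-X_n)\big)\ll Q^a\log Q .
$$

Fix $I\geq1$. Each sequence either lies in $S(v_\tau)$ with $\tau<I$, or has $\tau\geq I$. We cover the corresponding points as follows, where the cost of a cover means the sum of $\psi$ over the diameters.

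For a set $S(v)$ of the first kind, we apply Lemma \ref{tube} to the set $T_v(E)$ of Lemma \ref{edge}. The balls have radius $O(1/Q)$, and their cost is
$$
\ll\phi^s(v)Q^{1-s}\big(\log Q+\log N(v)\big)^\alpha\ll Q^{\theta_d-1}\,\PP(S(v))\big(\log Q+\log N(v)\big)^\alpha .
$$
These sets $S(v)$ are disjoint. By Jensen's inequality their total cost is
\begin{equation}\label{cost}
\ll Q^{\theta_d-1}\,\EE\big((\log Q+X_\tau)^\alpha\big)\ll Q^{\theta_d-1+a\alpha}(\log Q)^\alpha .
\end{equation}

For sequences with $\tau\geq I$, we cover the whole simplex $\De_{v_I}$, using Lemma \ref{tube} with $1$ in place of $Q$. The radii are $O((4/5)^{IL})$, and the total cost is
$$
\ll\EE\big(1_{\{\tau\geq I\}}(1+X_I)^\alpha\big)\leq\EE\big(1_{\{\tau\geq I\}}(1+X_\tau)^\alpha\big).
$$
This tends to $0$ as $I\to\infty$. By hypothesis, \eqref{cost} tends to $0$ as $Q\to\infty$. Hence $\calh^\psi(\calg_d)=0$.
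\end{proof}

\section{Stationary measures}

We now prove Theorem \ref{measures}. Let $\omega=(g_m)_{m\in\mathbb Z}$ be independent matrices with law $\nu$, and let $S$ be the shift. Oseledets' theorem provides a measurable basis $f_0(\omega),\dots,f_{d-1}(\omega)$ of unit row vectors such that
\begin{equation}\label{osel}
f_j(S^m\omega)\,g_m\cdots g_1=a_j(m)f_j(\omega),\qquad \frac1m\log|a_j(m)|\to\la_j .
\end{equation}
The space $\xi_k(\omega)$ spanned by $f_0,\dots,f_k$ is the annihilator of the vectors whose growth rate under $g_m\cdots g_1$ is less than $\la_k$. It therefore depends only on $g_1,g_2,\dots$. For fixed $\omega$, the functions
$$
y_j(x)=\frac{f_j(\omega)x}{f_0(\omega)x}\qquad(1\leq j<d)
$$
form an affine chart on a set of full $\mu$-measure. We regard them as random variables on $(\mathrm P(\RR^d),\mu)$. In these coordinates, Rapaport's Ledrappier--Young formula for projections and slices states the following.

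\begin{thm}[Rapaport \cite{rap}]\label{ly}
There are $\gamma_1,\dots,\gamma_{d-1}\in[0,1]$ with $h=\sum_j\gamma_j\chi_j$ such that, for almost every $\omega$ and each $1\leq k<d$:
\begin{enumerate}
\item[a)] the law of $(y_1,\dots,y_k)$ is exact dimensional, of dimension $\gamma_1+\dots+\gamma_k$;
\item[b)] the conditional law of $y_k$ given $y_1,\dots,y_{k-1}$ is almost surely exact dimensional, of dimension $\gamma_k$.
\end{enumerate}
\end{thm}

\begin{prop}\label{saturate}
If $1\leq n\leq d-2$ and $\gamma_{n+1}>0$, then $\gamma_n=1$.
\end{prop}

This proposition implies Theorem \ref{measures}. Indeed, it forces $(\gamma_j)$ to have the form $(1,\dots,1,\theta,0,\dots,0)$, so that $h=\chi(\sum_j\gamma_j)=\chi(\dim\mu)$, and $\chi$ is strictly increasing.

To prove the proposition, we compare the projection $P=(y_1,\dots,y_n)$ with nearby projections. Their existence is the content of the next lemma.

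\subsection{Nearby projections}

\begin{lemma}[Direction Lemma]\label{direction}
There is $\kappa>0$ such that the following holds for a set of $\omega$ of positive probability. There are an infinite set $\calm\subset\mathbb N$, non-zero reals $\de_m\to0$, and $\RR^n$-valued functions $P_m$ $(m\in\calm)$ such that:
\begin{enumerate}
\item[a)] $P_m=(y_1,\dots,y_{n-1},y_n+\de_my_{n+1})+O(|\de_m|^{1+3\kappa})$ for large $m$ on each bounded subset of the chart, with a constant independent of $m$;
\item[b)] $\EE_\mu(u\mid P_m)\to\EE_\mu(u\mid P)$ in $L^2(\mu)$, for every $u\in L^2(\mu)$;
\item[c)] the positive integers at distance more than $J$ from $\{\log_2(1/|\de_m|):m\in\calm\}$ have upper density tending to $0$ as $J\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar\mu$ be the law of $\xi_n(\omega)$ on the Grassmannian of $(n+1)$-dimensional spaces of row vectors. It is stationary for the transposed walk.

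Each such space $V$ defines a linear projection of $\mathrm P(\RR^d)$, and hence a conditional expectation operator $E_V$ on $L^2(\mu)$. For each $u$, the map $V\mapsto E_Vu$ is measurable, since it is a limit of conditional expectations on pulled-back dyadic partitions. Apply Lusin's theorem to a countable dense set of functions $u$, and recall that $\|E_V\|\leq1$. We obtain a compact set $K$ with $\bar\mu(K)>0$ on which $V\mapsto E_Vu$ is continuous for every $u\in L^2(\mu)$. By the martingale convergence theorem, for almost every $\omega$ with $\xi_n(\omega)\in K$,
\begin{equation}\label{mart}
\bar\mu\{V:Vg_m\cdots g_1\in K\}=\operatorname{Prob}(\xi_n\in K\mid g_1,\dots,g_m)\to1 .
\end{equation}

For any $\omega$, the Pl\"ucker coordinates of $V$ in the basis $(f_j(\omega))$ are non-zero for $\bar\mu$-almost every $V$, since $\bar\mu$ charges no hyperplane. Such a $V$ has a basis
$$
f_j(\omega)+\sum_{i>n}c_{ij}f_i(\omega)\qquad(0\leq j\leq n)
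$$
with $c_{n+1,n}\neq0$. Call $V$ \emph{$C$-regular at $\omega$} if all $|c_{ij}|\leq C$ and $|c_{n+1,n}|\geq1/C$. Let $\Omega_C$ be the set of $\omega$ at which the $C$-regular spaces have $\bar\mu$-measure greater than $1/2$. Fix $C$ so large that $\Omega_C$ has positive probability.

Take a typical $\omega$ with $\xi_n(\omega)\in K$, and let $\calm$ consist of the sufficiently large $m$ with $S^m\omega\in\Omega_C$. By \eqref{mart}, for each $m\in\calm$ there is a space $V$, $C$-regular at $S^m\omega$, such that $V_m:=Vg_m\cdots g_1$ lies in $K$. By \eqref{osel}, $V_m$ has the basis
$$
f_j'=f_j(\omega)+\sum_{i>n}c_{ij}\frac{a_i(m)}{a_j(m)}f_i(\omega)\qquad(0\leq j\leq n).
$$
Put $P_m(x)=(f_1'x,\dots,f_n'x)/f_0'x$ and $\de_m=c_{n+1,n}\,a_{n+1}(m)/a_n(m)$.

Every other pair $i>n\geq j$ has $\la_j-\la_i>\la_n-\la_{n+1}$. So the remaining coefficients are $O(|\de_m|^{1+3\kappa})$, for some $\kappa>0$ depending only on the exponents. Since $n\geq1$, this includes all the coefficients in $f_0'$, and a) follows. Also $V_m\to\xi_n(\omega)$ within $K$, which gives b).

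For c), note that $b(m)=\log_2|a_n(m)/a_{n+1}(m)|$ has bounded increments, because $\nu$ is finitely supported, and that $b(m)/m$ has a positive limit. For a large integer $p$, let $m(p)$ be the least $m$ with $b(m)\geq p$. Then $b(m(p))-p$ is bounded, $m(p)/p$ converges, and the map $p\mapsto m(p)$ has fibres of bounded size. By the ergodic theorem, the density of those $m$ for which $[m,m+R]$ misses $\calm$ tends to $0$ as $R\to\infty$. Since $\log_2(1/|\de_m|)-b(m)$ is bounded on $\calm$, part c) follows.
\end{proof}

\subsection{Entropy of the projection}

\begin{proof}[Proof of Proposition \ref{saturate}]
Fix $\omega$ satisfying both Theorem \ref{ly} and Lemma \ref{direction}. Fix a large integer $J$ and put $\eta=2^{-J}/J$. Entropies are in base $2$ in this proof, and $[\,\cdot\,]_p$ denotes the dyadic cube of side $2^{-p}$ containing a point.

\smallskip
\emph{Step 1: two measures with the same projection.}
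Since $\gamma_{n+1}>0$, the conditional law of $y_{n+1}$ given $P$ is almost surely not a point mass. Running through intervals with rational endpoints, we find intervals $I_0,I_1$ and bounded subsets $B_i\subset\{y_{n+1}\in I_i\}$ of the chart such that:
\begin{itemize}
\item the centres $z_0,z_1$ of the intervals are distinct, and their lengths are at most $\eta|z_0-z_1|/2$;
\item if $q_i=\mu(B_i\mid P)$, then $q=\min\{q_0,q_1\}$ is positive with positive probability.
\end{itemize}
Let $u_i=1_{B_i}\,q/(q_i\,\EE_\mu q)$, with $u_i=0$ where $q=0$. These are bounded probability densities, and $\EE_\mu(u_0\mid P)=\EE_\mu(u_1\mid P)$. So $P$ has the same law $\rho$ under $u_0\mu$ and under $u_1\mu$. This law has bounded support and is absolutely continuous with respect to the law of $P$ under $\mu$.

Let $(U,Y)\in\RR^{n-1}\times\RR$ have law $\rho$. Exact dimension passes to absolutely continuous measures, and for boundedly supported measures it equals the entropy dimension \cite{young}. Theorem \ref{ly} therefore gives
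$$
H([Y]_p\mid[U]_p)=\gamma_np+o(p)\qquad\hbox{and}\qquad H([Y]_p\mid U)=\gamma_np+o(p).
$$
With $M'=\lfloor(1+\kappa)M\rfloor$, it follows that, as $M\to\infty$,
\begin{equation}\label{entup}
\begin{aligned}
H([Y]_{M'}\mid[Y]_M,[U]_{M'})&\leq H([Y]_{M'}\mid[U]_{M'})-H([Y]_M\mid U)\\
&=\gamma_n(M'-M)+o(M).
\end{aligned}
\end{equation}

\smallskip
\emph{Step 2: approximate invariance.}
By Lemma \ref{direction} b), $\EE_\mu(u_0-u_1\mid P_m)\to0$ in $L^1(\mu)$. In other words, the laws of $P_m$ under $u_0\mu$ and $u_1\mu$ become close in total variation. For large $m\in\calm$ we may thus couple points $x_0$ and $x_1$, with laws $u_0\mu$ and $u_1\mu$, so that $P_m(x_0)=P_m(x_1)$ with probability at least $1-\eta$.

Put $t=\de_m(z_0-z_1)$ and $(U_i,Y_i)=P(x_i)$. Both pairs have law $\rho$. By Lemma \ref{direction} a), for large $m$ we have, with probability at least $1-\eta$,
$$
|Y_1-Y_0-t|\leq\eta|t|\qquad\hbox{and}\qquad\|U_1-U_0\|_\infty\leq|t|^{1+2\kappa}.
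$$
Extend this coupling to a stationary Markov chain $(U_k,Y_k)_{0\leq k<2^J}$. There is an event $G$, of probability at least $1-2^J\eta=1-1/J$, on which
\begin{equation}\label{chain}
|Y_k-Y_0-kt|\leq|t|\qquad\hbox{and}\qquad\|U_k-U_0\|_\infty\leq2^J|t|^{1+2\kappa}\qquad(0\leq k<2^J).
\end{equation}

\smallskip
\emph{Step 3: entropy over $J$ scales.}
Let $p=p_m=\lceil\log_2(1/|t|)\rceil$, and suppose that $M+J\leq p\leq M'$. If $M$ is large, then so is $m$, and $2^J|t|^{1+2\kappa}\leq2^{-M'}$. Choose $k$ uniformly in $\{0,\dots,2^J-1\}$, independently of the chain. Then $(U,Y):=(U_k,Y_k)$ has law $\rho$.

Condition on $G$ and on $(U_0,Y_0)$. The index $k$ is still uniform. By \eqref{chain}, each value of $[Y]_p$ is compatible with at most four values of $k$, so $[Y]_p$ has conditional entropy at least $J-2$. Also by \eqref{chain}, the pair $([Y]_{p-J},[U]_{M'})$ takes at most $5\cdot3^{n-1}$ values. Since conditioning does not increase entropy,
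\begin{equation}\label{window}
H([Y]_p\mid[Y]_{p-J},[U]_{M'})\geq\Big(1-\frac1J\Big)\big(J-\log_2(20\cdot3^{n-1})\big)\geq J-C_1,
\end{equation}
where $C_1$ depends only on $n$.

\smallskip
\emph{Step 4: summing over scales.}
Let $D_j=1-H([Y]_{j+1}\mid[Y]_j,[U]_{M'})\in[0,1]$. By \eqref{window}, the sum of $D_j$ over any interval $[p_m-J,p_m)$ contained in $[M,M')$ is at most $C_1$. The union of these intervals is the union of a subfamily covering no point more than twice. This subfamily has at most $2(M'-M)/J$ members.

Up to rounding, the numbers $p_m$ are a fixed translate of the numbers $\log_2(1/|\de_m|)$. By Lemma \ref{direction} c), at most $\eps_JM'+o(M)$ integers in $[M,M')$ are left uncovered, where $\eps_J\to0$ as $J\to\infty$. Hence
$$
H([Y]_{M'}\mid[Y]_M,[U]_{M'})=\sum_{j=M}^{M'-1}(1-D_j)\geq\Big(1-\frac{2C_1}J\Big)(M'-M)-\eps_JM'-o(M).
$$
Comparing this with \eqref{entup} gives $\gamma_n\geq1-2C_1/J-\eps_J(1+\kappa)/\kappa$. Letting $J\to\infty$ completes the proof.
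\end{proof}

\section{The lower bound}

We apply Theorem \ref{measures} to random walks which nearly attain the affinity exponent. Variational principles of this kind appear in \cite{ms,jlpx}. The following direct construction is enough here.

\begin{prop}\label{lower}
$\dim_H(\calg_d)\geq s_d$.
\end{prop}

\begin{proof}
Fix $s=k+\theta>0$ and $\eta>0$ with $s+2\eta<s_d$. Sort the words $v\in\calb^*$ into finite classes according to the integer parts of $\log\sigma_1(v),\dots,\log\sigma_d(v)$. By Lemma \ref{second}, there are $O((R+1)^{d-1})$ classes with $\lfloor\log\sigma_1\rfloor=R$, and on these $\phi^{s+2\eta}\ll e^{-2\eta R}\phi^s$. Since $Z(s+2\eta)=\infty$, \eqref{blocksum} shows that there are classes $W$, with arbitrarily large $R$, such that $\sum_{v\in W}\phi^s(v)\geq e^{\eta R}$. Fixing $v_0\in W$, we get
\begin{equation}\label{count}
\log\#W\geq\eta R-\log\phi^s(v_0)-O(1).
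\end{equation}

Given $\eps>0$, take $q$ from Lemma \ref{connect}. Let $\nu$ be the law of $g=A_vA_u$, where $v$ is uniform in $W$ and $u$ is independent with law $q$. The Zariski closure of the semigroup generated by the support of $\nu$ is a group. It contains $A_{v_0}$ and every $A_{v_0}A_i$, so it is $\SL_d(\RR)$. The compact set $\calg_d$ is mapped into itself by each $T_i$, so it carries the stationary measure $\mu$.

\smallskip
\emph{The exponents.} Submultiplicativity gives $\la_0\leq\log\|A_{v_0}\|+O_\eps(1)$. Let $z\in\wedge^j\RR^d$ be a unit vector. The quantity $\log|\wedge^jg\,z|-\log\|\wedge^jA_{v_0}\|$ is always at least $-O(R)-O_\eps(1)$. By Lemma \ref{connect}, it is at least $-O_\eps(1)$ with probability at least $1-\eps$. Therefore
$$
\la_0+\dots+\la_{j-1}\geq\inf_{|z|=1}\EE\log|\wedge^jg\,z|\geq\log\|\wedge^jA_{v_0}\|-O(\eps R)-O_\eps(1).
$$
Since
$$
\chi(s)=(1+s)\la_0-(1-\theta)(\la_0+\dots+\la_k)-\theta(\la_0+\dots+\la_{k+1}),
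$$
comparison with \eqref{phi} gives
\begin{equation}\label{chi}
\chi(s)\leq-\log\phi^s(v_0)+O(\eps R)+O_\eps(1).
\end{equation}

\smallskip
\emph{The entropy.} Let $x$ have law $\mu$ and be independent of $(v,u)$. The point $gx$ lies in $\De_v$. Almost surely it lies on the boundary of no $\De_w$, since $\mu$ charges no hyperplane. The simplices $\De_i=\{x\in\De:x_i\geq1/2\}$ have disjoint interiors. So the words $v'\in W$ with $gx\in\De_{v'}$ form a chain of prefixes. Along this chain, $N$ grows by a factor of at least $5/4$ at each step while remaining $\asymp e^R$. The chain therefore has $O(1)$ members. As $gx$ depends on $v$ only through $g$, the data processing inequality gives
\begin{equation}\label{ent}
h\geq H(v)-H(v\mid gx)\geq\log\#W-O(1).
\end{equation}

\smallskip
By \eqref{count}, \eqref{chi} and \eqref{ent}, we have $h-\chi(s)\geq(\eta-O(\eps))R-O_\eps(1)$. This is positive if we choose first $\eps$ small and then $R$ large. Theorem \ref{measures} now yields $\dim_H(\calg_d)\geq\dim\mu>s$.
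\end{proof}

\section{Numerical estimates}

Let $\beta_d$ be the critical exponent of the series $\sum_wN(w)^{-t}$. This is Baragar's exponent for the Markoff--Hurwitz equation in $d+1$ variables \cite{baragar,deleo}. Estimates of the following kind are known: see \cite{baragar} for a), and \cite{deleo} for the first inequality in b) and for the cases $d=3,4$ of the second. We include the short proof.

\begin{prop}\label{bounds}
For $d\geq3$:
\begin{enumerate}
\item[a)] $\log_2d\leq\beta_d<d$, and $\beta_d=\log_2d+O(d^{-0.58})$ with an absolute constant;
\item[b)] $(1-1/d)\beta_d\leq s_d\leq\beta_d$, and $1<s_d<d-1$.
\end{enumerate}
\end{prop}

\begin{proof}
a) The lower bound follows from $N(wi)\leq2N(w)$. For the upper bound, let $w$ end with the letter $j$, and put $x=c(w)/N(w)$, in the notation of the proof of Lemma \ref{norm}. Then $x_j\geq1/2$, and $N(wi^n)=N(w)(1+n(1-x_i))$. For $t>1$, convexity on the simplex $\{x_i\geq0,\ \sum_{i\neq j}x_i\leq1/2\}$ gives
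$$
\sum_{i\neq j}\sum_{n\geq1}\frac{N(wi^n)^{-t}}{N(w)^{-t}}\leq(d-2)\sum_{n\geq1}(1+n)^{-t}+\sum_{n\geq1}\Big(1+\frac n2\Big)^{-t}=\Lambda(t)-1,
$$
where
$$
\Lambda(t)=\big(1+(d-2)2^{-t}\big)\sum_{n\geq2}(2/n)^t .
$$
If $\Lambda(t)<2$, then the sum of $N(w)^{-t}$ over the words with $r$ maximal runs of equal letters decays geometrically in $r$. By continuity of $\Lambda$, we then have $\beta_d<t$.

Now $\Lambda(d)\leq\frac98\cdot8(\zeta(3)-1)<2$. Also $\sum_{n\geq2}(2/n)^t=1+O((2/3)^t)$ as $t\to\infty$, and $\log_2(3/2)>0.58$. So $\Lambda(\log_2d+d^{-0.58})<2$ for all large $d$.

b) The ratios $\sigma_j/\sigma_1$, $2\leq j\leq d$, are non-increasing and have product $\sigma_1^{-d}$. Together with Lemma \ref{second}, this gives
$$
N(w)^{-sd/(d-1)}\ll\phi^s(w)\ll N(w)^{-s}.
$$
For $d-2\leq s\leq d-1$, the same lemma and \eqref{phi} give $\phi^s(w)\ll N(w)^{d-2-2s}$. Since $\beta_d<d$, the latter bound shows that $s_d<d-1$. The displayed bounds then give $(1-1/d)\beta_d\leq s_d\leq\beta_d$. Finally, $(1-1/d)\log_2d\geq\frac23\log_23>1$.
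\end{proof}

\begin{proof}[Proof of Theorems \ref{short} and \ref{classical}]
Theorem \ref{short} follows from Theorem \ref{upper} with $\alpha=0$, together with Propositions \ref{lower} and \ref{bounds}. For $d=3$ we have $\theta_3=s_3-1$, and the condition in Theorem \ref{upper} becomes $\alpha(2s_3-3)<2-s_3$. Using $s_3<1.6854$ from \cite{deleo},
$$
0.84\,(2s_3-3)<0.3115<0.3146<2-s_3 ,
$$
which proves Theorem \ref{classical}.
\end{proof}

De Leo \cite{deleo} also proves that $\beta_4\geq2.74$ and $\beta_5>3$. Theorem \ref{short} and Proposition \ref{bounds} turn these into
$$
\dim_H(\calg_4)\geq2.055\qquad\hbox{and}\qquad\dim_H(\calg_5)>2.4 .
$$

\begin{rem}
We do not know whether the range of $\alpha$ in Theorem \ref{upper} is optimal, nor whether some gauge function gives $\calg_3$ positive and finite measure.
\end{rem}

\appendix

\section{Proof of Zariski density}

\begin{lemma}
For $d\geq3$, the semigroup generated by $A_1,\dots,A_d$ is Zariski dense in $\SL_d(\RR)$.
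\end{lemma}

\begin{proof}
The matrices $E_{ij}=e_i(\one-e_j)^T$ form a basis of the space of $d\times d$ matrices. They satisfy $E_{ij}E_{kl}=E_{il}$ if $j\neq k$, and $E_{ij}E_{jl}=0$. We have $A_i^n=I+nE_{ii}$. So the Zariski closure is an algebraic subgroup of $\SL_d(\RR)$ whose Lie algebra contains every $E_{ii}$. For distinct $i,j,k$, it also contains
$$
[E_{ii},E_{jj}]=E_{ij}-E_{ji}\qquad\hbox{and}\qquad[E_{kk},E_{ij}-E_{ji}]=(E_{kj}+E_{jk})-(E_{ki}+E_{ik}).
$$
These three families span a space of dimension $d+\binom d2+\big(\binom d2-1\big)=d^2-1$. The Lie algebra is therefore $\mathfrak{sl}_d(\RR)$.
\end{proof}

\end{document}
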